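\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{{\bf Sharp phase transition at the stationary state of the Abelian sandpile on $\Zd$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the stationary state of the Abelian sandpile on $\Zd$, $d\ge2$, is the critical point of a sharp phase transition. Delete each grain independently with an arbitrarily small probability $\eps$, and leave the toppling rule unchanged. Then the avalanche radius has an exponential tail, and the correlation length and the mean avalanche size lie between two negative powers of $\eps$. We also show that a bounded i.i.d.\ perturbation of the stationary state is stabilizable if its mean is negative, and is not stabilizable if its mean is positive. The proofs combine a large deviation bound for the mass of a recurrent configuration with a Peierls argument for spanning forests with many roots.

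\noindent
\textbf{Subclass:} 60K35, 82C20, 82B27
\end{abstract}

\section{Introduction and results}

Bak, Tang and Wiesenfeld \cite{BTW88} proposed the sandpile as a system that reaches a critical point without any tuning of parameters. Dhar \cite{D90} found its Abelian structure, and Majumdar and Dhar \cite{MD92} related it to uniform spanning trees. See \cite{H08,J18} for surveys.

Each site of a finite set $V\subset\Zd$ holds a number of grains. A site with at least $2d$ grains is \emph{unstable}, and it \emph{topples} by passing one grain to each neighbour. Grains that leave $V$ are lost. Repeatedly adding a grain at a random site and toppling until all sites are stable gives a Markov chain. As $V$ increases to $\Zd$ along boxes, its stationary law converges to a translation invariant measure $\nu$ \cite{AJ04}. The topplings caused by one extra grain at the origin form the \emph{avalanche}.

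Avalanches under $\nu$ have heavy tails. The probability of more than $t$ topplings is of order $t^{-1/2}$ for $d\ge5$ \cite{H20}. The same exponent holds on supercritical Galton-Watson trees under a moment condition, by the work of J\'arai, Ruszel and Saada \cite{JRS20}, which is our starting point. For $d=4$ see \cite{HS23}, and for $d=3$ the exponents were recently announced in \cite{LLS26}. Power-law lower bounds hold in every dimension $d\ge2$ \cite{BHJ17}. Avalanches are almost surely finite for $d\ge3$ \cite{JR08}. For $d=2$ this was proved only recently, by Bou-Rabee \cite{BR26}, with a negative power of $\log r$ as the bound on the tail of the radius.

In equilibrium models a critical point is also the boundary of a phase with exponential decay. For percolation this is the sharpness theorem of Menshikov \cite{Men86} and Aizenman and Barsky \cite{AB87}. It has long been argued that self-organized criticality should be understood in the same way \cite{DMVZ00}. The simplest form of this picture is false, since the threshold density for independent initial heights need not equal the density of $\nu$ \cite{FLW10}. Starting from $\nu$ itself, one side of the transition is known: Fey and Redig \cite{FR05} showed that adding a positive density of grains destroys stabilizability. On the other side, exponential decay is known for product measures of small density \cite{FMR09}, and for models in which topplings lose mass \cite{MRS04,JRS15,RRS18}. In the latter case the dynamics is changed and the system is started from its own stationary state, so that Dhar's formula for the expected number of topplings applies. To our knowledge, exponential decay has not been proved for the conservative dynamics in any state close to $\nu$, for any $d\ge2$.

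In this paper we prove it for every independent thinning of $\nu$. Let $\eta$ have law $\nu$, and obtain $\eta^\eps$ by deleting each grain of $\eta$ independently with probability $\eps$. Add one grain to $\eta^\eps$ at the origin $o$ and topple by the usual rule. Let $\Av$ be the set of sites that topple, $R$ the largest sup-norm of such a site ($R=0$ if there is none), $S$ the total number of topplings, and $N$ the number of topplings at $o$.

\begin{theorem}\label{thm:main}
For each $d\ge2$ there is $C=C(d)$ such that for all $0<\eps\le1/2$ and all $r,n\ge1$,
\[
 \Prob[R\ge r]\le 2\exp(-\eps^{C}r),
 \qquad
 \Prob[N\ge n]\le 2\exp(-\eps^{C}n^{d/2}).
\]
\end{theorem}

The mean avalanche size diverges at $\eps=0$ with power-law bounds on both sides.

\begin{theorem}\label{thm:mean}
For each $d\ge2$ there are $c>0$ and $C$ such that for all $0<\eps\le1/2$,
\[
 c\,\eps^{-1/3}\le \E|\Av|\le \E S\le \eps^{-C}.
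\]
For $d=2$ the lower bound improves to $\eps^{-5/8+o(1)}$ as $\eps\downarrow0$.
\end{theorem}

Define the correlation length as the least $L$ such that $\Prob[R\ge r]\le2e^{-r/L}$ for all $r$. Since $\E|\Av|\le C(1+L)^d$, the two theorems place $L$ between $c\,\eps^{-1/(3d)}$ and $\eps^{-C}$ for small $\eps$.

Our method also locates the transition for perturbations of both signs. Here heights may be negative. A configuration is \emph{stabilizable} if every site topples finitely many times.

\begin{theorem}\label{thm:threshold}
Let $d\ge2$, and let $(Z(x))_{x\in\Zd}$ be bounded i.i.d.\ integers, independent of $\eta$. Let $u(o)$ be the number of topplings at $o$ in the stabilization of $\eta+Z$.
\begin{enumerate}
\item[(i)] If $\E Z(o)<0$, then $\eta+Z$ is a.s.\ stabilizable, and $\Prob[u(o)\ge n]\le Ce^{-cn^{d/2}}$, with constants depending on $d$ and the law of $Z(o)$.
\item[(ii)] If $\E Z(o)>0$, then $u(o)=\infty$ a.s.
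\end{enumerate}
\end{theorem}

For $Z\ge0$, part (ii) is due to \cite{FR05}. We stress what is not proved here. We do not identify the exponents of the divergences in Theorem \ref{thm:mean}. Our upper bounds also degenerate as $\eps\downarrow0$, so they give neither the avalanche exponents of $\nu$ in the plane nor a power-law upper bound at $\eps=0$.

The thinned configuration is not recurrent. Hence neither Dhar's formula nor the correspondence between waves and spanning forests, on which \cite{BHJ17,H20,JRS20} rely, applies to its avalanches. We replace them by two estimates. First, if the origin topples many times, then a large box around it must absorb a positive density of grains, and this is incompatible with the origin toppling more often than any other site. Second, a single wave cannot travel far, even when it is started from a whole boundary. For this we cut the wave where its cross-section is small compared with its volume, and make the cross-section the root set of a spanning forest.

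Section \ref{sec:notation} fixes notation and collects preliminary facts. The two estimates are proved in Sections \ref{sec:number} and \ref{sec:spread}. They are combined in Section \ref{sec:avalanches} to give Theorems \ref{thm:main} and \ref{thm:mean}. Theorem \ref{thm:threshold} is proved in Section \ref{sec:signed}.

\section{Notation and preliminaries}\label{sec:notation}

Throughout, $d\ge2$. The constants $c,C$ depend only on $d$, except in Section \ref{sec:signed}, and may change from line to line. We write $\|\cdot\|$ for the sup-norm, $B_r(x)=\{y:\|y-x\|\le r\}$ and $B_r=B_r(o)$. For $A\subset\Zd$, let $\partial A$ be its outer vertex boundary, let $\deg(x,A)$ be the number of neighbours of $x$ in $A$, and put $f(A)=\sum_{x\in A}f(x)$. The Laplacian is
\[
 \Delta f(x)=\sum_{y\sim x}\big(f(x)-f(y)\big),
\]
and $\Delta_V$ is its restriction to functions that vanish outside $V$.

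\subsection{Abelian sandpile model on $\Zd$}

\subsubsection{Height configurations and odometers}

Let $\sigma:\Zd\to\Z$ and let $V$ be finite. Topple unstable sites of $V$ until none is left, and let $u_V(x)$ be the number of topplings at $x$. The final configuration is $\sigma-\Delta u_V$. The \emph{least action principle} \cite{FLP10} states that $u_V\le f$ for every $f:\Zd\to\{0,1,\dots\}$ such that $\sigma-\Delta f\le2d-1$ on $V$. The function $u_V$ increases with $V$, and its limit $u$ is the \emph{odometer} of $\sigma$.

A finite non-empty set $F$ is \emph{forbidden} for $\sigma$ if $\sigma(x)<\deg(x,F)$ for all $x\in F$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] No subset of $\{u_V>0\}$ is forbidden for $\sigma-\Delta u_V$.
\item[(ii)] If $F$ is forbidden for $\sigma$ and $M:=\max_{F\cup\partial F}u_V\ge1$, then $u_V\le M-1$ on $F$.
\item[(iii)] If $\sigma\le2d-1$ away from $o$, then every $x$ with $u_V(x)>0$ is joined to $o$ by a path on which $u_V\ge u_V(x)$. In particular $u_V\le u_V(o)$.
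\end{enumerate}
\end{lemma}

\begin{proof}
(i) Given $F\subset\{u_V>0\}$, take the site of $F$ whose last toppling is earliest. After that toppling its height is non-negative, and it later receives a grain from each of its neighbours in $F$.

(ii) Let $f=\min(u_V,M-1)$ on $F$ and $f=u_V$ elsewhere. At a site where $f=u_V$ we have $\sigma-\Delta f\le\sigma-\Delta u_V$. At any other site $x$ we have $(\sigma-\Delta f)(x)\le\sigma(x)+2d-\deg(x,F)\le2d-1$. Least action gives $u_V\le f$.

(iii) Let $j=u_V(x)$, and suppose that the component of $x$ in $\{u_V\ge j\}$ misses $o$. Lower $u_V$ to $j-1$ on this component. The resulting function $f$ has $\Delta f\ge0$ on the component and $\Delta f\ge\Delta u_V$ elsewhere. This contradicts least action.
\end{proof}

The next lemma is the standard maximum principle for recurrent configurations; compare \cite{BR21}.

\begin{lemma}\label{lem:comparison}
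Let $A$ be finite and let $f,f'$ be integer valued. Suppose that no subset of $A$ is forbidden for $\sigma-\Delta f$, and that $\sigma-\Delta f'\le2d-1$ on $A$. Then $\max_A(f-f')\le\max_{\partial A}(f-f')$.
\end{lemma}

\begin{proof}
Otherwise the set $F$ of maximizers of $f-f'$ on $A\cup\partial A$ lies in $A$. For $x\in F$ we have $\Delta(f-f')(x)\ge2d-\deg(x,F)$. Hence $(\sigma-\Delta f)(x)\le\deg(x,F)-1$, and $F$ is forbidden.
\end{proof}

Suppose that $w$ is integer valued, vanishes outside a box $B$, and satisfies $\sigma-\Delta w\le2d-1$ on $B$. Apply Lemma \ref{lem:basic}(i) and Lemma \ref{lem:comparison} with $A=B\cap\{u_V>0\}$. This gives
\begin{equation}\label{e:comparison}
 u_V(x)-w(x)\le\max\Big\{\max_{\partial B}u_V,\ \max|w|\Big\}
 \qquad\text{for all $x\in B$ with $u_V(x)>0$.}
\end{equation}

\subsubsection{Recurrent configurations and stationary measure}

We use the following facts from \cite{D90,H08}. A configuration $\eta:V\to\{0,\dots,2d-1\}$ is \emph{recurrent} if no subset of $V$ is forbidden for it. Equivalently, all of $V$ burns under the following rule: sites outside $V$ are burnt at the start, and $x$ burns once more than $2d-1-\eta(x)$ of its neighbours are burnt. The stationary law $\nu_V$ is uniform on the set $\cR_V$ of recurrent configurations. Each coset of $\Delta_V\Z^V$ in $\Z^V$ contains exactly one element of $\cR_V$. Hence, for a fixed $Z\in\Z^V$, sending $\eta$ to the recurrent configuration equivalent to $\eta+Z$ permutes $\cR_V$.

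\begin{lemma}\label{lem:density}
Let $Q\subset V$ be a cube of side $s$. Under $\nu_V$, and also under $\nu$, the law of $\eta|_Q$ has density at most $\exp(Cs^{d-1})$ with respect to $\nu_Q$.
\end{lemma}

\begin{proof}
The sites of $\Zd$ at sup-distance one from $Q$ form a connected set. Let $\Lambda$ be the part of this set that lies in $V$. Given $\eta\in\cR_V$, raise the heights on $\Lambda$ to $2d-1$. The result is recurrent, and in it all of $\Lambda$ can be burnt before any site of $Q$. Indeed, if the whole layer lies in $V$, then the first site of $Q\cup\Lambda$ to burn is in $\Lambda$, and it ignites the rest of $\Lambda$. Otherwise each component of $\Lambda$ has a neighbour outside $V$.

Therefore the configuration stays recurrent when its restriction to $Q$ is replaced by any element of $\cR_Q$. For fixed $\xi\in\cR_Q$ this defines a map from $\{\eta\in\cR_V:\eta|_Q=\xi\}\times\cR_Q$ to $\cR_V$ that is at most $(2d)^{|\Lambda|}$-to-one. Since $\eta|_Q$ always lies in $\cR_Q$, the claim follows for $\nu_V$. It passes to the weak limit $\nu$.
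\end{proof}

\subsubsection{Thinning and waves}

Mark each pair $(x,i)\in\Zd\times\{1,\dots,2d-1\}$ independently with probability $\eps$, and delete the $i$-th grain at $x$, if present, when $(x,i)$ is marked. Let $\cE$ be the set of sites all of whose $2d-1$ pairs are marked. Then $\cE$ is a site percolation with parameter
\[
 p=\eps^{2d-1},
\]
independent of $\eta$. Our upper bounds use only that $\eta^\eps\le\eta$ and that $\eta^\eps=0$ on $\cE$.

In Sections \ref{sec:number}--\ref{sec:avalanches}, $u_V$ and $u$ refer to $\sigma=\eta^\eps+\delta_o$. Thus $N=u(o)$. Following \cite{IKP94}, we call $N$ the number of \emph{waves}.

\subsection{Burning in an adaptive order}\label{subsec:burning}

Let $H$ be a finite connected multigraph with a root. A function $\kappa\ge0$ from the other vertices to the integers is \emph{superstable} if every non-empty set $F$ of non-root vertices contains a vertex $x$ with more than $\kappa(x)$ edges to the complement of $F$. If $H$ is obtained from $\Zd$ by identifying the complement of $V$ to the root, then $\eta$ is recurrent exactly when $\kappa=2d-1-\eta$ is superstable.

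To \emph{test} an edge $e$ from the root to a vertex $x$ means the following. If $\kappa(x)=0$, we \emph{accept} $e$, contract it, and discard loops. If $\kappa(x)\ge1$, we delete $e$ and lower $\kappa(x)$ by one. The next lemma is the adaptive form of the burning bijection \cite{MD92,CB03,CP05}.

\begin{lemma}\label{lem:explore}
Test edges one at a time, choosing each edge as a function of the earlier outcomes, until only the root is left. Sending $\kappa$ to the set of accepted edges is a bijection from superstable functions to spanning trees of $H$. If $\kappa$ is uniform, then given the outcomes up to any stopping time, the current function is a uniform superstable function on the current graph.
\end{lemma}

\begin{proof}
By the definition, the superstable functions with $\kappa(x)=0$ correspond to those of $H/e$. Those with $\kappa(x)\ge1$ correspond, after subtracting $\delta_x$, to those of $H\setminus e$, and there are none if $H\setminus e$ is disconnected. Spanning trees satisfy the same recursion. Both claims follow by induction on the number of edges.
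\end{proof}

\section{Upper bound on the number of waves}\label{sec:number}

In this section we prove the second half of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:waves}
For $0<\eps\le1/2$ and $n\ge1$ we have $\Prob[N\ge n]\le2\exp(-\eps^Cn^{d/2})$.
\end{theorem}

We need a large deviation bound of volume order for the mass, so that the surface cost in Lemma \ref{lem:density} is affordable.

\begin{lemma}\label{lem:mass}
Let $Q$ be a cube of side $s$ and let $0<\delta\le1$. There is a number $\mu=\mu(s,\delta)$ such that
\[
 \nu_Q\big[\,|\eta(Q)-\mu|>\delta s^d\,\big]\le C\exp(-c\,\delta^{2d+2}s^d).
\]
\end{lemma}

\begin{proof}
Let $T$ be a uniform spanning tree of $Q$ with its complement wired to a root. This graph has at most $2ds^d$ edges, which we regard as edges of $\Zd$. Given an ordering of the edges, $e\notin T$ is \emph{externally active} if it is the smallest edge of the cycle in $T\cup\{e\}$. Merino's theorem \cite{Mer97} states that, for any ordering, $\eta(Q)$ has the law of a constant plus the number $X$ of externally active edges. We order the edges by i.i.d.\ uniform labels, independent of $T$.

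Put $k=\lceil8d/\delta\rceil$. Let $X_k$ count the edges $e\notin T$ that have the smallest label on some cycle through $e$ of length at most $k$ in $T\cup\{e\}$. This definition makes sense for any edge set $T$. A cycle of the wired graph is a cycle or a path in $\Zd$, so such a cycle stays within distance $k$ of $e$. Therefore changing one label, or adding or removing one edge of $T$, changes $X_k$ by at most $Ck^d$.

For each $e\notin T$ whose cycle is longer than $k$, choose, as a function of $T$, a set of $k$ edges of the cycle that contains $e$ and is connected in $\Zd$. Let $X'$ count the edges $e$ that have the smallest label in their chosen set. Then
\[
 0\le X-X_k\le X',\qquad \E[X'\mid T]\le 2ds^d/k\le\delta s^d/4,
\]
and one label changes $X'$ by at most $Ck^d$.

Apply the bounded differences inequality \cite{McD89} to $X_k$ and $X'$, given $T$. To $\E[X_k\mid T]$ apply the theorem of Pemantle and Peres \cite{PP14}: if $T$ is a uniform spanning tree of a graph with $v$ vertices, and $f$ is $1$-Lipschitz in the Hamming distance, then $\Prob[f(T)-\E f(T)\ge t]\le\exp(-t^2/(8v))$. Each of the three deviations is at most $\delta s^d/4$, except with probability $C\exp(-c\delta^2s^d/k^{2d})$. On the remaining event, $|X-\E X_k|\le\delta s^d$.
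\end{proof}

We now solve the toppling equation in a box, allowing negative numbers of topplings. Fix $b\ge1$ and $0<a\le1$. Let $K\ge16d^2(2d+b)/a$ and $s$ be odd integers. Put $\rho=(Ks-1)/2$, and split $B=B_\rho$ into $K^d$ cubes of side $s$. For a deterministic $Z:B\to\Z$ with $|Z|\le b$, let $\xi\in\cR_B$ be equivalent to $\eta|_B+Z$, and put
\[
 w=\Delta_B^{-1}(\eta+Z-\xi).
\]
This function is integer valued, and we extend it by zero outside $B$.

\begin{proposition}\label{prop:signed}
We have $|w|\le(d+b/2)(\rho+1)^2$. If $Z(Q)\le-as^d$ for each of the $K^d$ cubes $Q$, then
\[
 \nu\Big[w(o)>-\frac{a(\rho+1)^2}{8d}\Big]\le CK^d\exp\big(C\rho^{d-1}-c\,a^{2d+2}s^d\big).
\]
If instead $Z(Q)\ge as^d$ for each cube, the same bound holds with $-w$ in place of $w$.
\end{proposition}

\begin{proof}
The functions $((\rho+1)^2-x_1^2)/2$ and $((\rho+1)^2-|x|_2^2)/(2d)$ both have Laplacian one. On $\partial B$ the first is non-negative and the second is non-positive. Hence $\Delta_B^{-1}1\le(\rho+1)^2/2$, which gives the bound on $|w|$. Moreover, the Green function $g=\Delta_B^{-1}\delta_o$ satisfies
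\begin{equation}\label{e:green1}
 g(B)=(\Delta_B^{-1}1)(o)\ge(\rho+1)^2/(2d).
\end{equation}

Next, $g(x)$ is non-increasing in each $|x_i|$. To see this, let $\theta$ be the reflection in the hyperplane $x_i=k+1/2$, where $k\ge0$. The antisymmetric function $g\circ\theta-g$ is superharmonic on $B\cap\{x_i>k\}$ and non-negative on the rest of the half-space $\{x_i>k\}$. By the maximum principle it is non-negative on the whole half-space. Also, comparison with $(\rho+1-|x_i|)/2$ gives $g(\{x_i=0\})\le(\rho+1)/2$. Summing along lines, we obtain
\[
 \sum_{\{x,y\}:\,x\sim y}|g(x)-g(y)|\le d(\rho+1).
\]
Let $g_Q$ be the average of $g$ over a cube $Q$. Joining pairs of points of $Q$ one coordinate at a time uses each edge at most $s^{d+1}$ times. Therefore
\begin{equation}\label{e:green2}
 \sum_Q\sum_{x\in Q}|g(x)-g_Q|\le sd(\rho+1)\le 2d(\rho+1)^2/K.
\end{equation}

By Lemma \ref{lem:density}, the law of $\eta|_B$ has density at most $\exp(C\rho^{d-1})$ with respect to $\nu_B$. So does the law of $\xi$, because $\eta|_B\mapsto\xi$ is a permutation of $\cR_B$. Apply Lemma \ref{lem:density} again inside $B$, and then Lemma \ref{lem:mass} with $\delta=a/4$. Outside an event of the stated probability, both $\eta(Q)$ and $\xi(Q)$ are within $as^d/4$ of $\mu$, for every cube $Q$.

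In that case $f=\eta+Z-\xi$ satisfies $f(Q)\le-as^d/2$ for every $Q$, and $|f|\le2d+b$. By \eqref{e:green1} and \eqref{e:green2},
\[
 w(o)=\sum_{x\in B} g(x)f(x)
 \le-\frac a2\,g(B)+\frac{2d(2d+b)(\rho+1)^2}{K}
 \le-\frac{a(\rho+1)^2}{8d}.
\]
The proof for the opposite sign is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:waves}]
The number of grains deleted at a site depends on $\eta$, so we first compare the thinning with a removal that is independent of $\eta$. Put $q=6^{-d}p^{2d+1}$, $a=q/4$ and $b=1$. Let $K$ be the least admissible odd integer, and let $s\ge\max(9,4/q)$ be odd. Let $Y$ be the set of $y\in3\Zd$ such that $y$ and all its neighbours lie in $\cE\cap B$, and let $Z=\delta_o-\one_Y$.

For each cube $Q$, the count $|Y\cap Q|$ dominates a binomial variable of mean at least $qs^d$. So, except with probability $K^d\exp(-qs^d/8)$, we have $Z(Q)\le1-qs^d/2\le-as^d$ for every $Q$. We condition on $\cE$ and apply Proposition \ref{prop:signed}.

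Let $\phi$ be the indicator of $\{y\in Y:\eta(y)=0\}$. We claim that
\begin{equation}\label{e:domination}
 \eta^\eps\le\eta-\one_Y+\Delta\phi.
\end{equation}
The sets formed by a point $y\in Y$ and its neighbours are disjoint. Away from these sets the claim is $\eta^\eps\le\eta$. On them $\eta^\eps=0$, so we need the right hand side to be non-negative. This is clear if $\eta(y)\ge1$. If $\eta(y)=0$, the right hand side equals $2d-1$ at $y$, and $\eta(x)-1$ at a neighbour $x$. The latter is non-negative, since two adjacent empty sites would form a forbidden set for $\eta$.

By \eqref{e:domination}, the function $w'=w+\phi$ satisfies $\eta^\eps+\delta_o-\Delta w'\le\xi\le2d-1$ on $B$. Suppose that $a(\rho+1)^2>8d$ and that we are outside the exceptional event of Proposition \ref{prop:signed}. Then $w'(o)<0$. By Lemma \ref{lem:basic}(iii), $\max_{\partial B}u_V\le u_V(o)$. Hence \eqref{e:comparison} at $x=o$ forces
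\[
 u_V(o)\le\max|w'|\le(d+1)(\rho+1)^2\qquad\text{for every $V$.}
\]

Given $n$, take the largest odd $s$ with $(d+1)(\rho+1)^2<n$. Since $K\le C/q$, we have $s\ge cq\sqrt n$ once $n\ge q^{-C}$. For such $n$, with $C$ large, the conditions on $s$ and $\rho$ above hold and the surface term in Proposition \ref{prop:signed} is negligible. Thus
\[
 \Prob[N\ge n]\le\exp(-cq^{3d+2}n^{d/2}).
\]
For $n<q^{-C}$, the bound in the theorem exceeds one if its exponent $C$ is large enough.
\end{proof}

\section{Upper bound on the spread of a wave}\label{sec:spread}

Write $\kappa=2d-1-\eta$. The \emph{fire from $A$ in $D$} is the following process. The sites of $A$ are burnt at the start. A site $x\in D\setminus\cE$ burns once more than $\kappa(x)$ of its neighbours are burnt. No other site burns.

Let $\ell_0=\ell_0(d)$ be a large integer, and put
\[
 \ell=\max\{\ell_0,\lceil p^{-2d}\rceil\},\qquad h=\lfloor\ell^{2/(3d)}\rfloor .
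\]
Then $ph\ge\ell^{1/(6d)}/2$. The \emph{blocks} $B_\ell(z)$, $z\in(2\ell+1)\Zd$, tile $\Zd$. Two blocks are \emph{adjacent} if their centres are at sup-distance $2\ell+1$. Let $\Gamma(z)$ be the set of sites of $B_{2\ell}(z)$ that are burnt by the fire in $B_{2\ell}(z)$ from the complement of this box. The block $B_\ell(z)$ is \emph{bad} if $\Gamma(z)$ meets $B_{\ell+1}(z)$, and \emph{good} otherwise.

\begin{theorem}\label{thm:peierls}
Let $m\ge1$. The probability that there are distinct blocks $Q_0=B_\ell,Q_1,\dots,Q_m$, with consecutive blocks adjacent and with at least $m/2$ of $Q_1,\dots,Q_m$ bad, is at most $C\ell m\,e^{-m}$.
\end{theorem}

The first step bounds the fire from a prescribed set. For one root, the comparison with a rooted forest goes back to \cite{IKP94,JR08}; see also \cite[Lemma 3]{JRS20}. We use many roots. We also burn the outside of a box first, as in \cite{JW14}, to avoid the divergence of the planar Green function.

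\begin{proposition}\label{prop:roots}
Let $B=B_r$ and $A=\{a_1,\dots,a_k\}\subset B$. Let $X\subset B$ consist of points at distance more than $2h$ from each other and more than $h$ from $A$. Put $D_1=2dr+1$ and $D_i=\min_{j<i}|a_i-a_j|_1$ for $i\ge2$. Then
\[
 \Prob[\text{the fire from $A$ in $B$ burns all of $X$}]\le(2d)^k\,D_1\cdots D_k\,e^{-ph|X|}.
\]
\end{proposition}

\begin{proof}
The event depends only on $\eta$ and $\cE$ in $B$. So it suffices to prove the bound when $\eta$ has law $\nu_V$, for a box $V\supset B$.

In the wired graph on $V$, test edges from the root to vertices outside $B$ for as long as there are any. Condition on the outcomes, and let $H$ be the graph that remains. It is connected, it contains $B$ with all its internal edges, and its root has a neighbour in $B$. By Lemma \ref{lem:explore}, the current function is a uniform superstable function on $H$. On $B$ it still equals $\kappa$.

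Let $H'$ be obtained from $H$ by identifying $A$ with the root. Forgetting the values on $A$ maps superstable functions of $H$ to superstable functions of $H'$, and this map is at most $(2d)^k$-to-one. Identifying one vertex with the root multiplies the number of spanning trees by the effective resistance between them \cite[Chapter 4]{LP16}, which is at most their graph distance. Hence $H'$ has at most $D_1\cdots D_k$ times as many spanning trees as $H$. Our event does not depend on $\kappa|_A$. It therefore suffices to bound its probability by $e^{-ph|X|}$ when $\kappa$ is a uniform superstable function on $H'$, independent of $\cE$.

Condition on $\cE$ and test the edges of $H'$ in two phases. In the first phase, test only edges that lead to $B\setminus\cE$ and that come from $A$ or from a vertex contracted earlier in this phase. Continue until no such edge is left. A vertex $x$ is contracted when the $(\kappa(x)+1)$-th edge leading to it is tested. So the vertices contracted in the first phase are exactly those burnt by the fire from $A$ in $B$. In the second phase, test the remaining edges in a fixed order.

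By Lemma \ref{lem:explore}, the resulting tree $T$ is uniform given $\cE$. Hence $T$ is independent of $\cE$. If $x\in X$ is burnt, then its path in $T$ to the root runs through $B\setminus\cE$ along lattice edges until it reaches $A$. Its first $h$ vertices lie in $B_h(x)$. These balls are disjoint. Thus, on our event, $T$ determines $h|X|$ distinct sites, none of which belongs to $\cE$. Given $T$, this has probability $(1-p)^{h|X|}$.
\end{proof}

The cost in Proposition \ref{prop:roots} is polynomial in $\ell$ for each root. The next lemma shows that in a bad block there are as many well separated burnt points as roots.

\begin{lemma}\label{lem:witness}
If $B_\ell(z)$ is bad, then there are sets $A,X\subset B_{2\ell}(z)$ with $|A|=|X|\ge1$ such that the points of $X$ are at distance more than $2h$ from each other and more than $h$ from $A$, and the fire from $A$ in $B_{2\ell}(z)$ burns $X$.
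\end{lemma}

\begin{proof}
Write $\Gamma_t=\Gamma(z)\cap B_t(z)$, so that $\Gamma_{\ell+1}$ is non-empty. There is $t\in[\ell+2,2\ell]$ with
\[
 |\Gamma_t\setminus\Gamma_{t-1}|\le\ell^{-3/4}|\Gamma_{t-1}|.
\]
Otherwise $|\Gamma_{2\ell}|\ge(1+\ell^{-3/4})^{\ell-1}$, which exceeds $(4\ell+1)^d$ when $\ell_0$ is large. Put $A=\Gamma_t\setminus\Gamma_{t-1}$ and $k=|A|$. Every burnt neighbour of a site of $\Gamma_{t-1}$ lies in $\Gamma_t$. Hence $k\ge1$, and by induction on the burning order the fire from $A$ burns all of $\Gamma_{t-1}$.

For large $\ell_0$ we have $|\Gamma_{t-1}|\ge k\ell^{3/4}>2k(4h+1)^d$. At most $k(2h+1)^d$ sites are within distance $h$ of $A$. So we can choose $k$ suitable points of $\Gamma_{t-1}$ greedily.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:peierls}]
There are at most $3^{dm}$ sequences of blocks. If at least half of $Q_1,\dots,Q_m$ are bad, then $j\ge m/(2\cdot3^d)$ of the bad blocks have centres that are congruent modulo $3(2\ell+1)$. There are at most $2^m$ choices for this subsequence. Fix one, with centres $z_1,\dots,z_j$ in the order of the sequence. The boxes $B_{3\ell}(z_i)$ are disjoint and lie in $B_r$, where $r=(m+2)(2\ell+1)$. Moreover,
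\[
 \sum_{i<j}|z_{i+1}-z_i|_1\le dm(2\ell+1).
\]

If all $j$ blocks are bad, Lemma \ref{lem:witness} gives sets $A_i,X_i\subset B_{2\ell}(z_i)$ of a common size $k_i\ge1$. For a given $k_i$ there are at most $(4\ell+1)^{2dk_i}$ choices of this pair. Apply Proposition \ref{prop:roots} to $\bigcup_iA_i$ and $\bigcup_iX_i$, listing the roots block by block. A root that is not the first in its block contributes a distance of at most $4d\ell$. The first root of $A_{i+1}$ contributes at most
\[
 4d\ell+|z_{i+1}-z_i|_1\le4d\ell\,\exp\big(|z_{i+1}-z_i|_1/(4d\ell)\big).
\]
The product of all the distances is therefore at most $(2dr+1)\,e^m(4d\ell)^{\sum_ik_i}$. Summing over the sets, we obtain
\[
 \Prob[\text{all $j$ blocks are bad}]\le(2dr+1)\,e^m\Big(\sum_{k\ge1}\lambda^k\Big)^j,
 \qquad \lambda=8d^2\ell\,(4\ell+1)^{2d}e^{-ph}.
\]
Since $ph\ge\ell^{1/(6d)}/2$, we have $\lambda\le1/(2\ell)$ for large $\ell_0$, and the sum over $k$ is at most $1/\ell$. The probability in the theorem is thus at most
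\[
 (2dr+1)\,(2e\,3^d)^m\,\ell^{-m/(2\cdot3^d)}.
\]
This is at most $C\ell m\,e^{-m}$ when $\ell_0$ is large.
\end{proof}

\section{From waves to avalanches}\label{sec:avalanches}

\subsection{Upper bound on the radius}

Crossing a good block costs the avalanche one wave.

\begin{lemma}\label{lem:good}
Let $B_\ell(z)$ be a good block with $z\ne o$. If $x\in B_\ell(z)$ and $u_V(x)\ge1$, then there is $x'\in B_{2\ell+1}(z)$ with $u_V(x')\ge u_V(x)+1$.
\end{lemma}

\begin{proof}
Let $F$ be the set of unburnt sites of $B_{2\ell}(z)$ that have at least one unburnt neighbour, for the fire that defines $\Gamma(z)$. Since the block is good, $B_\ell(z)\subset F$. Every unburnt neighbour of a site of $F$ belongs to $F$.

A site $y\in F\setminus\cE$ has at most $\kappa(y)$ burnt neighbours, so $\eta^\eps(y)\le\eta(y)<\deg(y,F)$. A site $y\in F\cap\cE$ has $\eta^\eps(y)=0<\deg(y,F)$. As $o\notin F$, the set $F$ is forbidden for $\eta^\eps+\delta_o$. Now apply Lemma \ref{lem:basic}(ii).
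\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bound on $N$ is Theorem \ref{thm:waves}. For the radius, we claim the following. If $u_V(x)\ge1$, then there is a sequence of blocks from the block of $x$ to $B_\ell$, with consecutive blocks equal or adjacent, in which at most $u_V(o)-u_V(x)$ entries are good blocks other than $B_\ell$.

We use downward induction on $u_V(x)$. Follow the path from $x$ to $o$ given by Lemma \ref{lem:basic}(iii). If it meets no good block other than $B_\ell$, we are done. Otherwise, stop at the first such block. Lemma \ref{lem:good} gives a site $x'$, in the same block or an adjacent one, with $u_V(x')\ge u_V(x)+1$. Continue with the sequence that the induction hypothesis provides for $x'$. This proves the claim.

Suppose that $R\ge m(2\ell+1)$ and $N\le m/2$. Choose $V$ and $x$ with $\|x\|\ge m(2\ell+1)$ and $u_V(x)\ge1$. Erase loops from the sequence in the claim, reverse it, and keep its first $m+1$ blocks. This gives a sequence as in Theorem \ref{thm:peierls}. Hence
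\[
 \Prob[R\ge m(2\ell+1)]\le\Prob[N>m/2]+C\ell m\,e^{-m}
 \le2\exp(-\eps^Cm/2)+C\ell m\,e^{-m},
\]
where we used $d\ge2$ in the last step. Take $m=\lfloor r/(2\ell+1)\rfloor$ and recall that $\ell\le\eps^{-C}$. If $r$ exceeds a large enough power of $1/\eps$, we obtain $\Prob[R\ge r]\le\exp(-\eps^{C'}r)$. For smaller $r$ the bound in the theorem exceeds one, after increasing its exponent.
\end{proof}

\subsection{Bounds on the mean size}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
By Lemma \ref{lem:basic}(iii), $|\Av|\le S\le N(2R+1)^d$. The upper bound follows from Theorem \ref{thm:main} and the Cauchy--Schwarz inequality.

For the lower bound, let $\Av^0$ be the set of sites that topple in the avalanche of $\eta$ itself. By \cite[Theorem 1.5]{BHJ17}, $\nu[|\Av^0|\ge t]\ge ct^{-2/3}$ for all $d\ge2$, and this probability is at least $t^{-3/8+o(1)}$ for $d=2$. Let $t=\lceil1/\eps\rceil$. On the event $|\Av^0|\ge t$, choose, as a function of $\eta$, a legal sequence of topplings for $\eta+\delta_o$ that involves exactly $t$ distinct sites. With conditional probability $(1-\eps)^{(2d-1)t}\ge c$, none of these sites carries a mark. The same sequence is then legal for $\eta^\eps+\delta_o$. Therefore $\E|\Av|\ge ct\,\nu[|\Av^0|\ge t]$, which gives both lower bounds.
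\end{proof}

\section{Perturbations of either sign}\label{sec:signed}

In this section $u_V$ and $u$ refer to $\sigma=\eta+Z$, and constants may depend on the law of $Z(o)$.

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Choose $b\ge1$ with $|Z|\le b$, and $0<a\le1$ with $2a\le|\E Z(o)|$. Fix $K$ as in Proposition \ref{prop:signed}. By Hoeffding's inequality, the hypothesis of that proposition on the sums $Z(Q)$ holds, with the sign of $\E Z(o)$, except with probability $Ce^{-c\rho^d}$. Since $Z$ is independent of $\eta$, the conclusion about $w(o)$ also holds except with probability $Ce^{-c\rho^d}$.

(i) For large real $n$, let $\rho(n)$ be the largest number of the form $(Ks-1)/2$, with $s$ odd, such that $(d+b/2)(\rho(n)+1)^2<n$. It is of order $\sqrt n$. Call $(x,n)$ \emph{regular} if the function $w$ constructed in the box $B_{\rho(n)}(x)$ satisfies $w(x)\le-a(\rho(n)+1)^2/(8d)$. By translation invariance, $(x,n)$ fails to be regular with probability at most $Ce^{-cn^{d/2}}$.

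Suppose that $(x,n)$ is regular and $u_V(x)\ge n$. Since $\max|w|<n$, inequality \eqref{e:comparison} gives a site $x'$ with
\[
 \|x'-x\|=\rho(n)+1,\qquad u_V(x')\ge(1+\gamma)n,
\]
for a constant $\gamma>0$. Put $n_i=(1+\gamma)^in$. If $u(o)\ge n$, choose $V$ with $u_V(o)\ge n$ and iterate this step, starting from $x_0=o$. Since $u_V$ is bounded, the iteration must reach a pair $(x_i,n_i)$ that is not regular. It satisfies $\|x_i\|\le C\sqrt{n_i}$. Hence
\[
 \Prob[u(o)\ge n]\le\sum_{i\ge0}Cn_i^{d/2}\exp(-cn_i^{d/2})\le C\exp(-c'n^{d/2}).
\]
By translation invariance, $u$ is a.s.\ finite everywhere.

(ii) On $B=B_\rho$, the configuration $\sigma-\Delta w$ is recurrent and $\sigma-\Delta u_B$ is stable. Both $w$ and $u_B$ vanish on $\partial B$, so Lemma \ref{lem:comparison} gives $w\le u_B\le u$. Thus $u(o)\ge a(\rho+1)^2/(8d)$ with probability at least $1-Ce^{-c\rho^d}$. Letting $\rho\to\infty$ completes the proof.
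\end{proof}

\end{document}
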